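\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\frakI}{\mathfrak{I}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
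\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Mean values for systems of quadratic forms]{Sharp mean values for arbitrary\\ systems of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L15 (Primary) 11D45, 11P55, 11H06, 42B25 (Secondary)}

\begin{document}
\begin{abstract}
We determine, up to a power of the logarithm, all moments of order $p\ge2$ of the exponential sum attached to any system of integral quadratic forms, and the number of integer zeros in a box of any system of integral bilinear forms.
The exponents are maxima over pairs of rational subspaces, and they can be strictly smaller than those given by sharp decoupling inequalities.
We also obtain the Hardy--Littlewood formula for $n$ quadratic forms whose non-trivial rational linear combinations have rank greater than $4n$.
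\end{abstract}
\maketitle

\section{Introduction}

Fix integers $d,n\ge1$ and a tuple $P=(P_1,\dotsc,P_n)$ of quadratic forms in $d$ variables with integer coefficients.
For an integer $N\ge2$, consider the exponential sum
\begin{equation}
F_N(\alpha,\beta):=\sum_{t\in\{1,\dotsc,N\}^d}e\bigl(\alpha\cdot P(t)+\beta\cdot t\bigr),
\quad (\alpha,\beta)\in\T^n\times\T^d.
\end{equation}
Its moment of even order $2s$ is the number $J_s(N)$ of solutions $t_1,\dotsc,t_{2s}\in\{1,\dotsc,N\}^d$ of the translation-dilation invariant system
\begin{equation}\label{eq:system}
\sum_{i=1}^{s}(t_i-t_{s+i})=0,
\qquad
\sum_{i=1}^{s}\bigl(P(t_i)-P(t_{s+i})\bigr)=0.
\end{equation}
Let $B(x,y):=P(x+y)-P(x)-P(y)$.
For this or any other bilinear map $B$, and for subspaces $U,W$, we write $B(U,W)$ for the linear span of the vectors $B(x,y)$ with $x\in U$ and $y\in W$.
For $\theta\ge0$, put
\begin{equation}\label{eq:gamma}
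\gamma(\theta):=\max_{U,W\le\Q^d}\Bigl(\theta(\dim U+\dim W)-2\dim B(U,W)\Bigr).
\end{equation}

\begin{theorem}\label{thm:mean}
For every $P$ and every real $p\ge2$, we have
\begin{equation}\label{eq:mean}
N^{d+\gamma(\frac p2-1)}
\lesssim
\int_{\T^{n+d}}\abs{F_N}^p
\lesssim
N^{d+\gamma(\frac p2-1)}(\log N)^C,
\end{equation}
with constants depending on $P$ and $p$.
If $p$ is an even integer, then the constants in the upper bound depend only on $d$ and $p$.
\end{theorem}

No non-degeneracy is assumed here, so the theorem gives the growth exponent of $J_s(N)$ for every system \eqref{eq:system} and every $s$.
The same proof determines the growth exponent of every system of bilinear equations.
Throughout, $\abs{\cdot}$ is the maximum norm.

\begin{theorem}\label{thm:bilinear}
Let $B:\Z^a\times\Z^b\to\Z^n$ be bilinear, and let $X,Y\ge1$.
Let $\calZ(X,Y)$ be the number of integer solutions of $B(x,y)=0$ with $\abs x\le X$ and $\abs y\le Y$, and put
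\[
M(X,Y):=\max_{U\le\Q^a,\ W\le\Q^b}\frac{X^{\dim U}\,Y^{\dim W}}{(XY)^{\dim B(U,W)}}.
\]
Then, with $C=C(a,b)$,
\begin{equation}\label{eq:bilinear}
M(X,Y)\lesssim_B\calZ(X,Y)\lesssim_{a,b}M(X,Y)(\log 3XY)^C.
\end{equation}
\end{theorem}

The case $p<3$ of the argument controls the minor arcs for the equations $P(t)=\nu$.
Let $\calB\subset[-1,1]^d$ be an axis-parallel box with side lengths in $(0,1]$.
For $r\in(\Q/\Z)^n$ of order $q$ and $\tau\in\R^n$, let
\[
G(r):=q^{-d}\sum_{t\bmod q}e(r\cdot P(t)),
\qquad
I(\tau):=\int_{\calB}e(\tau\cdot P(t))\dif t.
\]
The singular series and the singular integral are
\[
\frakS(\nu):=\sum_{r\in(\Q/\Z)^n}G(r)e(-r\cdot\nu),
\qquad
\frakI(\mu):=\int_{\R^n}I(\tau)e(-\tau\cdot\mu)\dif\tau.
\]

\begin{theorem}\label{thm:HL}
Assume that, for all subspaces $U,W\le\Q^d$ with $B(U,W)\ne\Q^n$,
\begin{equation}\label{eq:hyp}
\codim U+\codim W>4\codim B(U,W).
\end{equation}
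Then $\frakS$ and $\frakI$ converge absolutely, and there is $\delta=\delta(n)>0$ such that, uniformly in $\nu\in\Z^n$,
\begin{equation}\label{eq:HL}
\#\{t\in\Z^d\cap N\calB : P(t)=\nu\}
=\frakS(\nu)\frakI(\nu/N^2)N^{d-2n}+O(N^{d-2n-\delta}).
\end{equation}
Moreover, $\frakS(\nu)>0$ if $P(t)=\nu$ has a non-singular solution in $\Z_\ell^d$ for every prime $\ell$, and $\frakI(\mu)>0$ if $P(t)=\mu$ has a non-singular solution in the interior of $\calB$.
\end{theorem}

The method relies on the description of quadratic exponential sums by lattices.
It does not give an analogue of Theorem~\ref{thm:mean} for systems of higher degree, and we leave that problem open.

\subsection{Relation to previous work}
The table lists cases in which the upper bound in \eqref{eq:mean} was known, with $N^\epsilon$ in place of the logarithm.
\begin{center}
\begin{tabular}{lll}
\toprule
Forms & Moments & Reference\\
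\midrule
linearly independent & $p\ge6(d+n)$ & \cite{PPW13}\\
$n=1$, non-degenerate & all & \cite{BD15,BD17}\\
$n=2$, $d\le4$ or $n=d=3$, non-degenerate & all & \cite{GZK20} and references there\\
all quadratic monomials & all & \cite{BD16,GZ19}\\
arbitrary & see below & \cite{GOZZ23}\\
\bottomrule
\end{tabular}
\end{center}
All rows but the first are consequences of $\ell^pL^p$ decoupling inequalities for the graph of $P$.
Guo and Zorin-Kranich \cite{GZK20} set up a framework for such inequalities on general quadratic surfaces.
Guo, Oh, Zhang, and Zorin-Kranich \cite{GOZZ23} then found the sharp decoupling exponent for every $P$.

To compare their result with ours, let $\gamma_k$ be defined as in \eqref{eq:gamma}, but with subspaces of $k^d$, where $k\supset\Q$ is a field.
Since $B$ is symmetric,
\begin{equation}\label{eq:nested}
B(U\cap W,U+W)\subset B(U,W),
\end{equation}
so the maximum may be restricted to $U\subset W$.
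For such a pair, the restriction of $\lambda\cdot P$ to $W$ is invariant under translation by $U$ exactly when $\lambda\perp B(U,W)$.
With this translation, the main theorem of \cite{GOZZ23} says that the $\ell^pL^p$ decoupling exponent is $\frac1p\gamma_\R(\frac p2-1)$.
The resulting mean value estimate is
\begin{equation}\label{eq:real-bound}
\int\abs{F_N}^p\lesssim_\epsilon N^{d+\gamma_\R(\frac p2-1)+\epsilon}.
\end{equation}
Although the decoupling inequality is sharp, \eqref{eq:real-bound} need not be, because an extremal real subspace may contain few integer points.
Theorem~\ref{thm:mean} shows that only rational subspaces count.
For even $p$, it also gives the sharp discrete form of the $\ell^pL^p$ decoupling inequality.

\begin{corollary}\label{cor:weights}
For every integer $s\ge1$ and all complex numbers $c_t$,
\[
\int_{\T^{n+d}}\Bigl|\sum_{t\in\{1,\dotsc,N\}^d}c_t\,e(\alpha\cdot P(t)+\beta\cdot t)\Bigr|^{2s}
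\lesssim_{d,s}N^{\gamma(s-1)}(\log N)^C\sum_t\abs{c_t}^{2s}.
\]
\end{corollary}

Bilinear systems have been counted by the circle method when the number of variables is large and the singular loci are small \cite{Sch14}.
Singular systems have been studied one at a time.
A recent example is the equation for a pair of commuting matrices \cite{BSW24,LSZ26}, for which the results of \cite{LSZ26} are more precise than \eqref{eq:bilinear}.
We know of no earlier formula for the exponent of a general system.

The formula \eqref{eq:HL} goes back to Birch \cite{Bir62}.
Dietmann \cite{Die15} and Schindler \cite{Sch15} obtained it when every non-trivial rational combination of the $P_j$ has rank greater than $2n(n+1)$.
Rydin Myerson \cite{RM18} obtained it when every non-trivial real combination has rank greater than $8n$.
Kim and Yeon \cite{KY26} recently reached $d\ge4n+1$ for smooth complete intersections, by combining the circle method with homogeneous dynamics.
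Their work is the closest to Theorem~\ref{thm:HL}, and the smooth case of that theorem is due to them.
The point of \eqref{eq:hyp} is that it is a condition over $\Q$ alone.
It covers the rank and smoothness conditions just quoted, by the following lemma, proved in Appendix~\ref{sec:rank}.

\begin{lemma}\label{lem:rank}
Each of the following conditions implies \eqref{eq:hyp}.
\begin{enumerate}
\item $\rank(\lambda\cdot P)>4n$ for every $\lambda\in\Q^n\setminus\{0\}$.
\item $d\ge4n+1$, and $\nabla P_1,\dotsc,\nabla P_n$ are linearly independent at every non-zero complex zero of $P$.
\end{enumerate}
\end{lemma}

\subsection{Necessity of rational subspaces and of the hypothesis}\label{sec:necessity}
We first give a system with $\gamma\ne\gamma_\R$.
We use the elementary inequality
\begin{equation}\label{eq:rank}
\rank(\lambda\cdot P)\le\codim U+\codim W
\quad\text{for }\lambda\in B(U,W)^\perp,
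\end{equation}
which holds because the matrix of $\lambda\cdot B$ maps $U$ into $W^\perp$.

Let $D>1$ be squarefree, and identify $\Z^8$ with the set of $(x_1,x_2,y_1,y_2)\in\Z[\sqrt D]^4$.
Let $P$ consist of the six integer coordinates of
\begin{equation}\label{eq:example}
(x_1\bar x_1,\ x_2\bar x_2,\ x_1\bar x_2,\ x_1y_1+x_2y_2)\in\Z^2\times\Z[\sqrt D]^2,
\end{equation}
where the bar is Galois conjugation.
A rational combination of these forms equals $h(x)+\Tr(\mu(x_1y_1+x_2y_2))$, with $h$ Hermitian and $\mu\in\Q(\sqrt D)$.
Its rank is $8$ if $\mu\ne0$, and twice the rank of $h$ otherwise.
Given rational $U,W$, let $j$ be the dimension of $B(U,W)^\perp$, and let $\rho$ be the largest rank of a form in that space.
By \eqref{eq:rank},
\[
\dim U+\dim W-2\dim B(U,W)\le4+2j-\rho.
\]
We have $\rho\ge2$ if $j\ge1$, $\rho\ge4$ if $j\ge4$, and $\rho=8$ if $j\ge5$.
So the right-hand side is at most $8$, and the pair $(\Q^8,0)$ shows that $\gamma(1)=8$.

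Over a field $k$ containing $\sqrt D$, the conditions $x_1=x_2=0$ define a subspace $U$ of dimension $6$.
On it, the forms in \eqref{eq:example} and their conjugates all vanish, except for $\bar x_1\bar y_1+\bar x_2\bar y_2$.
Taking $W=U$ gives $\gamma_k(1)\ge10$.
Thus $J_2(N)=N^{16+o(1)}$, whereas the exponent in \eqref{eq:real-bound} is at least $18$.

Passing to another completion of $\Q$ does not repair this in general.
Take the three systems with $D=13,17,221$, in disjoint sets of variables.
Then $J_2(N)=N^{48+o(1)}$, so $\gamma(1)=24$.
Every completion $k$ of $\Q$ contains one of the three square roots, so direct sums of the above subspaces give $\gamma_k(1)\ge26$.

Next, the bound $4n$ in Lemma~\ref{lem:rank}(1) is optimal for every $n$.
Let $E$ be a number field of degree $n$, and let $P$ consist of the coordinates of $x_1x_2-x_3x_4$ on $\mathcal O_E^4$.
Every non-trivial rational combination has rank exactly $4n$.
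For each prime $\ell$ that splits completely in $E$, there are at least $\ell-1$ points $r$ of order $\ell$ with $G(r)=\ell^{-2}$.
These primes have positive density, so $\frakS$ does not converge absolutely.

Finally, suppose that the inequality \eqref{eq:hyp} is strictly reversed for some pair $U,W$.
Then Parseval's identity and Theorem~\ref{thm:mean} give
\[
\int_{\T^n}\sup_\beta\abs{F_N(\alpha,\beta)}\dif\alpha
\ge N^{-d}\int\abs{F_N}^3\gtrsim N^{\gamma(1/2)}\ge N^{d-2n+1/2}.
\]
In that case, no bound for the absolute value of the exponential sum that is uniform in the linear terms can lead to \eqref{eq:HL}.

\subsection{Overview of the proof}
Weyl differencing bounds $F_N(\alpha,\beta)$ by the number of short vectors in a lattice $\Lambda_T(\alpha)$, where $T=N^2$.
That number is controlled by the smallest covolumes of sublattices of each rank.
Moments of such quantities were estimated by Eskin, Margulis, and Mozes \cite{EMM98}, and applied to quadratic exponential sums by Buterus, G\"otze, Hille, and Margulis \cite{BGHM22}.
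From \cite{EMM98} we take the following dichotomy: either the minimal sublattice of a given rank is essentially unique, or its covolume is controlled by sublattices of other ranks.
We also take the idea of closing the resulting system of inequalities with a weight that is quadratic in the rank.

In the case of a unique sublattice, the usual argument increases $T$ and averages over a real perturbation of $\alpha$.
The bound has to hold for the worst real position of the sublattice, so it cannot distinguish a rational subspace from a real one.
The new step is to move in the other direction, and to choose the way of moving after the sublattice is known.
The minimal sublattice determines a pair of rational subspaces $U,W$ of height $T^{O(1)}$.
This pair has good reduction at some prime $\ell\lesssim\log T$, see Section~\ref{sec:primes}.
We replace $(T,\alpha)$ by $(T/\ell^j,\ell^j\alpha)$ for as long as the same subspace remains the unique minimizer.
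Good reduction shows that, among the preimages of $\ell^j\alpha$, only a proportion $\ell^{-j\dim B(U,W)}$ can occur, see Section~\ref{sec:scale}.
This accounts for the last term in \eqref{eq:gamma}.
There are few choices of $\ell$ and $j$, and for this reason the loss is only logarithmic.

Auxiliary primes of good reduction are familiar from $p$-adic treatments of mean values, such as \cite{PPW13}, and from the determinant method \cite{HB02}.
There the prime is adapted to a solution of the equations.
Here it is adapted to a point $\alpha$ of the dual torus.
The device that makes our bounds uniform in the coefficients is also borrowed from \cite{HB02}.

\subsection{A lattice point formulation}
All upper bounds will be deduced from one estimate.
Let $B:\Z^a\times\Z^b\to\Z^n$ be bilinear, and let $\norm B$ be the largest absolute value of a coefficient of $B$.
For $\alpha\in\R^n$, define the $b\times a$ matrix $B_\alpha$ by $y\cdot B_\alpha x=\alpha\cdot B(x,y)$.
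For $X,Y\ge1$, the quantity
\begin{equation}
\calN_{X,Y}(\alpha):=\#\bigl\{(x,\xi)\in\Z^a\times\Z^b : \abs x\le X,\ \abs{B_\alpha x+\xi}\le1/Y\bigr\}
\end{equation}
depends only on the class of $\alpha$ in $\T^n$.

\begin{theorem}\label{thm:lattice}
Let $\theta>0$ and $\calL:=\log(2+XY+\norm B)$. Then
\begin{equation}\label{eq:lattice}
\int_{\T^n}\bigl(Y^b\calN_{X,Y}(\alpha)\bigr)^\theta\dif\alpha
\lesssim
\calL^C\max_{U\le\Q^a,\ W\le\Q^b}\frac{\bigl(X^{\dim U}Y^{\dim W}\bigr)^\theta}{(XY)^{\dim B(U,W)}}.
\end{equation}
The constants depend only on $a,b,n,\theta$.
\end{theorem}

We prove this in Section~\ref{sec:general}.
Section~\ref{sec:specific} derives Theorem~\ref{thm:HL}, Corollary~\ref{cor:weights}, and the upper bounds in Theorems~\ref{thm:mean} and~\ref{thm:bilinear}.

\subsection{Sharpness of the exponents}\label{sec:sharp}
We now prove the lower bounds.
Fix rational subspaces $U,W$, and write $u,w,z$ for the dimensions of $U$, $W$, and $B(U,W)$.
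There are finitely many such triples, so constants may depend on $U$ and $W$.

For \eqref{eq:bilinear}, take any of the $\gtrsim X^u$ points $x\in U_\Z$ with $\abs x\le X$.
On the $\gtrsim Y^w$ points $y\in W_\Z$ with $\abs y\le Y/2$, the linear map $B(x,\cdot)$ takes $\lesssim(XY)^z$ values.
Differences within a largest fiber give $\gtrsim Y^w(XY)^{-z}$ solutions of $B(x,y)=0$ with $\abs y\le Y$.
It remains to sum over $x$.

For \eqref{eq:mean}, we may assume that $N$ is large and, by \eqref{eq:nested}, that $U\subset W$.
Put $\Box:=\{1,\dotsc,N\}^d$.
For a coset $\sigma$ of $U_\Z$ in $\Z^d$, let $F_\sigma$ be the part of $F_N$ with $t\in\sigma$.
The average of $\abs{F_N(\alpha,\beta+\beta')}^2$ over $\beta'$ in the annihilator of $U_\Z$ equals $\sum_\sigma\abs{F_\sigma(\alpha,\beta)}^2$.
Since $p\ge2$, it follows that
\begin{equation}\label{eq:cosets}
\int\abs{F_N}^p
\ge\int\Bigl(\sum_\sigma\abs{F_\sigma}^2\Bigr)^{p/2}
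\ge\sum_\Sigma\int\Bigl(\sum_{\sigma\subset\Sigma}\abs{F_\sigma}^2\Bigr)^{p/2},
\end{equation}
where $\Sigma$ runs over the cosets of $W_\Z$.
We keep only the $\gtrsim N^{d-w}$ cosets $\Sigma=c+W_\Z$ with $c\in[N/3,2N/3]^d$.
Each contains $\gtrsim N^w$ points of $\Box$, and these lie in $\lesssim N^{w-u}$ cosets $\sigma$.

Fix bases $x_1,\dotsc,x_u$ of $U_\Z$ and $\zeta_1,\dotsc,\zeta_z$ of $B(U,W)_\Z$, and a small constant $\epsilon>0$.
The conditions
\[
\norm{\alpha\cdot\zeta_j}_\T\le\epsilon N^{-2}\quad(j\le z),
\qquad
\norm{\beta\cdot x_j+\alpha\cdot B(x_j,c)}_\T\le\epsilon N^{-1}\quad(j\le u)
\]
define a set of measure $\gtrsim N^{-2z-u}$.
If $t$ and $t+x$ lie in $\Sigma\cap\Box$ and $x\in U_\Z$, then their phases differ by
\[
\alpha\cdot\bigl(B(x,t-c)+P(x)\bigr)+\bigl(\beta\cdot x+\alpha\cdot B(x,c)\bigr).
\]
The vector $B(x,t-c)+P(x)$ lies in $B(U,W)_\Z$ and has size $O(N^2)$.
So on our set the difference is $O(\epsilon)$ modulo $1$, and $\abs{F_\sigma}\ge\frac12\#(\sigma\cap\Box)$ for all $\sigma\subset\Sigma$.
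By Cauchy--Schwarz, $\sum_{\sigma\subset\Sigma}\abs{F_\sigma}^2\gtrsim N^{u+w}$ there.
Hence \eqref{eq:cosets} is
\[
\gtrsim N^{d-w}N^{-2z-u}N^{(u+w)p/2}=N^{d+(\frac p2-1)(u+w)-2z},
\]
as required.

\begin{remark}
Some logarithmic factor in \eqref{eq:mean} is unavoidable.
For $P(t)=t^2$ one has $J_3(N)\gtrsim N^3\log N$, see \cite[p.~118]{Bou93}.
We make no attempt to find the best $C$.
\end{remark}

\subsection*{Notation}
We write $\T=\R/\Z$, $e(x)=e^{2\pi ix}$, and $\norm x_\T$ for the distance from $x$ to $\Z$.
The relation $U\le V$ means that $U$ is a linear subspace of $V$.
A subspace $U\le\Q^a$ is identified with its real span, and $U_\Z:=U\cap\Z^a$.
The letter $\ell$ is a prime.
The value of the constant $C$ may differ between occurrences.

\section{General bilinear maps}\label{sec:general}

In this section we prove Theorem~\ref{thm:lattice}.
Constants depend only on $a,b,n,\theta$.
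Let $m:=a+b$, and let $\pi:\R^a\times\R^b\to\R^a$ be the first projection.

\subsection{Covolumes}
Let $\Lambda\subset\R^m$ be a lattice of full rank.
A subspace $V\le\R^m$ is \emph{$\Lambda$-rational} if it is spanned by $V\cap\Lambda$.
Sums and intersections of such subspaces are again $\Lambda$-rational.
Let $D_\Lambda(V)$ be the Euclidean covolume of $V\cap\Lambda$ in $V$, with $D_\Lambda(0)=1$.
Let $D_i(\Lambda)$ be the minimum of $D_\Lambda(V)$ over $\Lambda$-rational subspaces of dimension $i$.
A subspace attaining it is an \emph{$i$-minimizer} of $\Lambda$.

We need three standard facts.
The first is \cite[Lemma 5.6]{EMM98}.
The second combines Minkowski's second theorem with Hadamard's inequality.
The third is the usual bound for the number of lattice points in terms of successive minima, see \cite[Chapter 12]{Dav05}.

\begin{lemma}\label{lem:facts}
Let $V,V'$ be $\Lambda$-rational, and let $i=\dim V$.
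\begin{enumerate}
\item\label{it:submod} $D_\Lambda(V\cap V')D_\Lambda(V+V')\le D_\Lambda(V)D_\Lambda(V')$.
\item\label{it:mink} $D_\Lambda(V)$ is comparable to the minimum of $\abs{v_1}\dotsm\abs{v_i}$ over linearly independent $v_1,\dotsc,v_i\in V\cap\Lambda$.
\item\label{it:count} For $X>0$, we have $\#(\Lambda\cap[-X,X]^m)\lesssim\max_{0\le j\le m}X^j/D_j(\Lambda)$.
\end{enumerate}
\end{lemma}

For $T>0$ and $\alpha\in\T^n$, define
\[
\Lambda_T(\alpha):=\bigl\{\bigl(x,T(B_\alpha x+\xi)\bigr) : x\in\Z^a,\ \xi\in\Z^b\bigr\}.
\]
This lattice has covolume $T^b$, and
\begin{equation}\label{eq:N-lattice}
\calN_{X,Y}(\alpha)=\#\bigl(\Lambda_{XY}(\alpha)\cap[-X,X]^m\bigr).
\end{equation}
If $T\ge1$, then all its non-zero vectors have norm at least $1$, and it contains $m$ independent vectors of norm at most $T$.
Therefore
\begin{equation}\label{eq:trivial}
1\lesssim D_i(\Lambda_T(\alpha))\lesssim T^m\quad\text{for }T\ge1.
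\end{equation}

\subsection{Good primes}\label{sec:primes}
To a subspace $V\le\R^m$ we attach the pair
\[
U(V):=\pi(V),
\qquad
W(V):=\{y\in\R^b : y\cdot\eta=0\text{ whenever }(0,\eta)\in V\}.
\]
The \emph{type} of $V$ is the triple $(u,w,z)$ of dimensions of $U(V)$, $W(V)$, and $B(U(V),W(V))$.
Since $\dim(V\cap\ker\pi)=b-w$, we have
\begin{equation}\label{eq:dimV}
\dim V=u+b-w.
\end{equation}
If $V$ is $\Lambda_T(\alpha)$-rational, then $U(V)$ and $W(V)$ are defined over $\Q$, even when $\alpha$ is irrational.
Indeed, $\pi$ maps the lattice into $\Z^a$.
Also, $\ker\pi$ is $\Lambda_T(\alpha)$-rational, so $V\cap\ker\pi$ is spanned by vectors in $\{0\}\times T\Z^b$.

\begin{definition}\label{def:good}
Let $\Lambda=\Lambda_T(\alpha)$, and let $V$ be $\Lambda$-rational of type $(u,w,z)$.
Write $U=U(V)$ and $W=W(V)$.
A prime $\ell$ is \emph{good} for $(V,\Lambda)$ if
\begin{enumerate}
\item $\ell$ does not divide the index $[U_\Z:\pi(V\cap\Lambda)]$, and
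\item among the vectors $B(x,y)$ with $x\in U_\Z$ and $y\in W_\Z$, there are $z$ that are linearly independent modulo $\ell$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
Let $T\ge1$, and let $V$ be an $i$-minimizer of $\Lambda=\Lambda_T(\alpha)$.
Then some prime $\ell\lesssim\log(2+T+\norm B)$ is good for $(V,\Lambda)$.
\end{lemma}

\begin{proof}
Call an integer or an integer vector \emph{small} if its norm is at most $(2+T+\norm B)^{O(1)}$.
Represent $\alpha$ by a point of $[0,1)^n$.
Non-zero vectors of $\Lambda$ have norm at least $1$.
So, by \eqref{eq:trivial} and Lemma~\ref{lem:facts}\eqref{it:mink}, the space $V$ is spanned by lattice vectors
\[
\bigl(x_k,T(B_\alpha x_k+\xi_k)\bigr),\quad1\le k\le i,
\]
of norm $O(T^m)$.
The integer vectors $x_k$ and $\xi_k$ are then small.

The $x_k$ span $U$, and $u$ independent ones generate a sublattice of $\pi(V\cap\Lambda)$.
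Since $U_\Z$ has covolume at least $1$, the index $M_1:=[U_\Z:\pi(V\cap\Lambda)]$ is at most the covolume of that sublattice.
Hence $M_1$ is small.

The space $V\cap\ker\pi$ consists of the vectors $(0,T\sum_kc_k\xi_k)$ with $\sum_kc_kx_k=0$.
Thus $y\in W$ if and only if the functional $c\mapsto\sum_kc_k\,y\cdot\xi_k$ factors through $c\mapsto\sum_kc_kx_k$.
Equivalently, there is $y'\in\R^a$ with
\[
y'\cdot x_k+y\cdot\xi_k=0\quad\text{for all }k.
\]
By Cramer's rule, the solutions $(y',y)$ of this system are spanned by small integer vectors.
So $W$ is spanned by small integer vectors $y_j$.
The vectors $B(x_k,y_j)$ are small and span $B(U,W)$.
The matrix formed by them has a small non-zero $z\times z$ minor $M_2$, where $M_2=1$ if $z=0$.

Every prime not dividing $M_1M_2$ is good.
By Chebyshev's estimate, there is such a prime of size $O(\log(2\abs{M_1M_2}))$.
\end{proof}

\subsection{Change of scale}\label{sec:scale}
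For a positive integer $Q$, we have
\begin{equation}\label{eq:super}
\Lambda_{T/Q}(Q\alpha)=\bigl\{\bigl(x,T(B_\alpha x+\xi/Q)\bigr) : x\in\Z^a,\ \xi\in\Z^b\bigr\}.
\end{equation}
This lattice contains $\Lambda_T(\alpha)$ with index $Q^b$.
In particular, the two lattices have the same rational subspaces.

\begin{lemma}\label{lem:scale}
Let $\Lambda=\Lambda_T(\alpha)$ and $\Lambda'=\Lambda_{T/Q}(Q\alpha)$.
If $V$ is $\Lambda$-rational of type $(u,w,z)$, then
\[
Q^{b-w}\le D_\Lambda(V)/D_{\Lambda'}(V)\le Q^b.
\]
\end{lemma}

\begin{proof}
The ratio is the order of $(V\cap\Lambda')/(V\cap\Lambda)$.
This group embeds in $\Lambda'/\Lambda$, which gives the upper bound.
It contains a copy of $(V_0\cap\Lambda')/(V_0\cap\Lambda)$, where $V_0:=V\cap\ker\pi$.
By \eqref{eq:super}, we have $V_0\cap\Lambda'=Q^{-1}(V_0\cap\Lambda)$, and this lattice has rank $b-w$.
\end{proof}

The next lemma is the only place where good reduction is used.

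\begin{lemma}\label{lem:fiber}
Let $Q=\ell^j$ with $j\ge0$, let $\alpha^*\in\T^n$, and let $V$ be $\Lambda_{T/Q}(\alpha^*)$-rational of type $(u,w,z)$.
Then there are at most $Q^{n-z}$ points $\alpha\in\T^n$ such that $Q\alpha=\alpha^*$ and $\ell$ is good for $(V,\Lambda_T(\alpha))$.
\end{lemma}

\begin{proof}
Let $\alpha,\alpha'\in\R^n$ represent two such points, so that $\alpha-\alpha'=c/Q$ with $c\in\Z^n$.
The spaces $U=U(V)$ and $W=W(V)$ depend only on $V$.
Let $M$ be the product of the indices in Definition~\ref{def:good}(1) for $\alpha$ and for $\alpha'$.
Then $\ell\nmid M$.

Let $x\in U_\Z$.
By the choice of $M$, there are $\xi,\xi'\in\Z^b$ such that
\[
\bigl(Mx,T(MB_\alpha x+\xi)\bigr)\in V,
\qquad
\bigl(Mx,T(MB_{\alpha'}x+\xi')\bigr)\in V.
\]
The difference of these vectors lies in $V\cap\ker\pi$.
Hence, for every $y\in W_\Z$,
\[
\frac MQ\,c\cdot B(x,y)+y\cdot(\xi-\xi')=0.
\]
It follows that $c\cdot B(x,y)\equiv0\pmod Q$.

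Pairing with the $z$ vectors in Definition~\ref{def:good}(2) defines a homomorphism $(\Z/Q\Z)^n\to(\Z/Q\Z)^z$.
It is surjective, because one of its $z\times z$ minors is a unit.
Its kernel has $Q^{n-z}$ elements and contains $c$.
Fixing $\alpha'$ and varying $\alpha$ gives the claim.
\end{proof}

\subsection{Stopping time argument}
Write $T_0:=XY$, and choose $\kappa\in[0,1]$ with $X=T_0^\kappa$ and $Y=T_0^{1-\kappa}$.
Let
\begin{equation}\label{eq:omega}
\omega:=\max_{U\le\Q^a,\ W\le\Q^b}\Bigl(\theta\bigl(\kappa\dim U-(1-\kappa)\codim W\bigr)-\dim B(U,W)\Bigr).
\end{equation}
The maximum in \eqref{eq:lattice} equals $Y^{b\theta}T_0^\omega$.
For $0\le i\le m$, define
\[
h_i(T,\alpha):=\frac{T^{\kappa i}}{D_i(\Lambda_T(\alpha))},
\qquad
A_i:=\sup_{1\le T\le T_0}T^{-\omega}\int_{\T^n}h_i(T,\alpha)^\theta\dif\alpha.
\]
The $A_i$ are finite by \eqref{eq:trivial}.
The pairs $(0,\Q^b)$ and $(\Q^a,0)$ show that $\omega\ge0$ and $\omega\ge\theta(\kappa m-b)$.
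Since $h_0=1$ and $h_m=T^{\kappa m-b}$, we obtain
\begin{equation}\label{eq:boundary}
A_0=A_m=1.
\end{equation}

\begin{proposition}\label{prop:recursion}
For $0<i<m$, we have
\[
A_i\lesssim\calL^C\Bigl(1+\max_{1\le k\le\min(i,m-i)}(A_{i-k}A_{i+k})^{1/2}\Bigr).
\]
\end{proposition}

\begin{proof}
Denote the bracket by $A^*$, and put
\[
g(S,\alpha):=1+\sum_{1\le k\le\min(i,m-i)}\bigl(h_{i-k}(S,\alpha)h_{i+k}(S,\alpha)\bigr)^{1/2}.
\]
By Cauchy--Schwarz and $\omega\ge0$,
\begin{equation}\label{eq:g}
\int_{\T^n}g(S,\alpha)^\theta\dif\alpha\lesssim S^\omega A^*
\quad\text{for }1\le S\le T_0.
\end{equation}
Suppose that $V$ is an $i$-minimizer of $\Lambda_S(\alpha)$, and that another $\Lambda_S(\alpha)$-rational subspace $V'\ne V$ of dimension $i$ has covolume at most $K$ times that of $V$.
Lemma~\ref{lem:facts}\eqref{it:submod} gives $D_{i-k}D_{i+k}\le KD_i^2$, where $k=i-\dim(V\cap V')\ge1$.
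In that situation,
\begin{equation}\label{eq:rival}
h_i(S,\alpha)\le K^{1/2}g(S,\alpha).
\end{equation}

Fix $T\in[1,T_0]$.
Where the $i$-minimizer of $\Lambda_T(\alpha)$ is not unique, \eqref{eq:rival} holds with $S=T$ and $K=1$.
By \eqref{eq:g}, these $\alpha$ contribute $O(T^\omega A^*)$ to the integral of $h_i(T,\cdot)^\theta$.

To each remaining $\alpha$ we attach the following data.
\begin{itemize}
\item $V$ is the unique $i$-minimizer of $\Lambda:=\Lambda_T(\alpha)$, and $(u,w,z)$ is its type.
\item $\ell$ is the least prime that is good for $(V,\Lambda)$. By Lemma~\ref{lem:good}, $\ell\lesssim\calL$.
\item $Q=\ell^j$ is the largest power of $\ell$ such that $Q\le T$ and $V$ is the unique $i$-minimizer of $\Lambda':=\Lambda_{T/Q}(Q\alpha)$. It exists, since $Q=1$ has both properties.
\end{itemize}
We claim that
\begin{equation}\label{eq:stop}
h_i(T/Q,Q\alpha)\lesssim\ell^m g(T/Q,Q\alpha).
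\end{equation}
If $T/Q<\ell$, this follows from \eqref{eq:trivial} and $g\ge1$.
Otherwise, let $\Lambda'':=\Lambda_{T/(\ell Q)}(\ell Q\alpha)$.
By maximality of $Q$, there is a $\Lambda''$-rational subspace $V'\ne V$ of dimension $i$ with $D_{\Lambda''}(V')\le D_{\Lambda''}(V)$.
Lemma~\ref{lem:scale}, applied to $\Lambda'\subset\Lambda''$, gives
\[
D_{\Lambda'}(V')\le\ell^bD_{\Lambda''}(V')\le\ell^bD_{\Lambda''}(V)\le\ell^bD_{\Lambda'}(V).
\]
So \eqref{eq:stop} follows from \eqref{eq:rival} with $K=\ell^b$.

The subspace $V$ is an $i$-minimizer of both $\Lambda$ and $\Lambda'$.
By Lemma~\ref{lem:scale} and \eqref{eq:dimV},
\[
\frac{h_i(T,\alpha)}{h_i(T/Q,Q\alpha)}
=Q^{\kappa i}\frac{D_{\Lambda'}(V)}{D_\Lambda(V)}
\le Q^{\kappa u-(1-\kappa)(b-w)}.
\]
The pair $U(V),W(V)$ is defined over $\Q$, so it is admissible in \eqref{eq:omega}.
Together with \eqref{eq:stop}, this shows that
\begin{equation}\label{eq:pointwise}
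h_i(T,\alpha)^\theta\lesssim\calL^CQ^{\omega+z}g(T/Q,Q\alpha)^\theta.
\end{equation}

Partition the remaining $\alpha$ into $O(\calL^2)$ sets according to the values of $\ell$, $j$, and $z$.
These sets are Borel.
Indeed, for $\alpha\in[0,1)^n$ the rational subspaces are indexed by the countably many subspaces of $\Q^m$; for each index the covolumes are continuous in $\alpha$, and the type and the good primes are constant.

Let $E$ be one of these sets.
For $\alpha\in E$, the subspace $V$ can be recovered from $\alpha^*:=Q\alpha$, because it is the unique $i$-minimizer of $\Lambda_{T/Q}(\alpha^*)$.
By Lemma~\ref{lem:fiber}, each $\alpha^*$ therefore has at most $Q^{n-z}$ preimages in $E$.
Using \eqref{eq:g}, we get
\begin{align*}
\int_Eg(T/Q,Q\alpha)^\theta\dif\alpha
&=Q^{-n}\int_{\T^n}\#\{\alpha\in E:Q\alpha=\alpha^*\}\,g(T/Q,\alpha^*)^\theta\dif\alpha^*\\
&\lesssim Q^{-z}(T/Q)^\omega A^*.
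\end{align*}
The powers of $Q$ cancel against those in \eqref{eq:pointwise}, and $\int_Eh_i(T,\alpha)^\theta\dif\alpha\lesssim\calL^CT^\omega A^*$.
It remains to sum over $E$ and take the supremum over $T$.
\end{proof}

\subsection{Maximum principle}
\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
By Proposition~\ref{prop:recursion}, there is $K$ with $2\le K\lesssim\calL^C$ such that, for $0<i<m$,
\[
1+A_i\le K\max_{1\le k\le\min(i,m-i)}\bigl((1+A_{i-k})(1+A_{i+k})\bigr)^{1/2}.
\]
Let $A:=\max_{0\le i\le m}(1+A_i)K^{-2i(m-i)}$, a finite positive number.
Suppose that the maximum is attained at some $0<i<m$.
Since
\[
(i-k)(m-i+k)+(i+k)(m-i-k)=2i(m-i)-2k^2,
\]
we obtain $A\le K^{1-2k^2}A$ for some $k\ge1$, which is impossible.
So the maximum is attained at $i=0$ or $i=m$, and $A=2$ by \eqref{eq:boundary}.
Thus $A_i\lesssim\calL^C$ for all $i$.

By \eqref{eq:N-lattice} and Lemma~\ref{lem:facts}\eqref{it:count}, we have $\calN_{X,Y}(\alpha)\lesssim\max_ih_i(T_0,\alpha)$.
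Hence the left-hand side of \eqref{eq:lattice} is $\lesssim\calL^CY^{b\theta}T_0^\omega$, as claimed.
\end{proof}

\section{Specific counting problems}\label{sec:specific}

\subsection{Bilinear equations}
The following classical estimate, compare \cite[Chapter 13]{Dav05}, connects exponential sums with $\calN_{X,Y}$.

\begin{lemma}\label{lem:weyl}
For $X,Y\ge1$, we have
\[
\sum_{\abs x\le X}\prod_{j=1}^b\min\bigl(Y,\norm{(B_\alpha x)_j}_\T^{-1}\bigr)
\lesssim_{a,b}(\log 3Y)^b\,Y^b\calN_{X,Y}(\alpha).
\]
\end{lemma}

\begin{proof}
Split $[-X,X]^a$ into $2^a$ cubes of side $X$, and split $\T^b$ into cubes of side $1/\lceil Y\rceil$.
Taking differences, we see that at most $\calN_{X,Y}(\alpha)$ integer points $x$ of a given cube of the first kind have $B_\alpha x$ in a given cube of the second kind.
The maxima of the product over the cubes of the second kind sum to $O((Y\log3Y)^b)$.
\end{proof}

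\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:bilinear}]
By orthogonality,
\[
\calZ(X,Y)=\int_{\T^n}\sum_{\abs x\le X}\sum_{\abs y\le Y}e(y\cdot B_\alpha x)\dif\alpha.
\]
We sum the geometric series in $y$, and apply Lemma~\ref{lem:weyl} and Theorem~\ref{thm:lattice} with $\theta=1$.
This gives
\begin{equation}\label{eq:nonuniform}
\calZ(X,Y)\lesssim_{a,b,n}M(X,Y)\bigl(\log(2+XY+\norm B)\bigr)^C.
\end{equation}

To remove the dependence on $n$ and $\norm B$, consider all rational bilinear forms that vanish at every solution counted by $\calZ(X,Y)$.
They form a space defined by linear equations with integer coefficients of size at most $XY$.
By Cramer's rule, it is spanned by $ab$ integral forms, possibly with repetitions or zeros, whose coefficients are $O_{a,b}((XY)^{ab})$.
Let $B'$ be the map with these components.
The components of $B$ lie in their span, so $\dim B'(U,W)\ge\dim B(U,W)$ for all $U,W$.
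Now \eqref{eq:nonuniform} for $B'$ gives \eqref{eq:bilinear} for $B$.
\end{proof}

\subsection{Mean values}
From now on, $a=b=d$ and $B(x,y)=P(x+y)-P(x)-P(y)$.
Let $\Box$ be the set of integer points in an axis-parallel box with sides of length at most $N$.
We have
\[
\Bigl|\sum_{t\in\Box}e(\alpha\cdot P(t)+\beta\cdot t)\Bigr|^2
\le\sum_{\abs x\le N}\Bigl|\sum_{t\in\Box\cap(\Box-x)}e(t\cdot B_\alpha x)\Bigr|.
\]
The inner sum runs over a box, so Lemma~\ref{lem:weyl} gives
\begin{equation}\label{eq:differencing}
\sup_\beta\Bigl|\sum_{t\in\Box}e(\alpha\cdot P(t)+\beta\cdot t)\Bigr|^2
\lesssim_d(\log N)^dN^d\calN_{N,N}(\alpha).
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:mean}]
For $p=2$ the integral is $N^d$, and $\gamma(0)=0$.
Let $p>2$ and $\theta:=p/2-1$.
By Parseval's identity in $\beta$, then \eqref{eq:differencing}, and then Theorem~\ref{thm:lattice},
\[
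\int\abs{F_N}^p
\le N^d\int_{\T^n}\sup_\beta\abs{F_N(\alpha,\beta)}^{2\theta}\dif\alpha
\lesssim_{d,n,p}\bigl(\log(2+N^2+\norm B)\bigr)^CN^{d+\gamma(\theta)}.
\]

Suppose that $p=2s$.
Consider the rational quadratic forms that satisfy the second equation in \eqref{eq:system} at every solution counted by $J_s(N)$.
They form a space that contains $P_1,\dotsc,P_n$ and is defined by linear equations with integer coefficients of size $O(sN^2)$.
This space is spanned by $d^2$ integral forms with coefficients of size $O_{d,s}(N^{2d^2})$.
Replacing $P$ by these forms leaves $J_s(N)$ unchanged and does not increase $\gamma$.
This proves the assertion on uniformity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weights}]
Fix $i$ and a value of $t_i$.
Translate the solutions of \eqref{eq:system} with this value of $t_i$ by all vectors in $\{1,\dotsc,N\}^d$.
The results are distinct solutions counted by $J_s(2N)$.
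So there are at most $N^{-d}J_s(2N)$ solutions with the given $t_i$.
The integral in the corollary is at most the sum over all solutions of
$\prod_i\abs{c_{t_i}}\le\frac1{2s}\sum_i\abs{c_{t_i}}^{2s}$.
It is therefore at most $N^{-d}J_s(2N)\sum_t\abs{c_t}^{2s}$, and Theorem~\ref{thm:mean} applies.
\end{proof}

\subsection{Minor arcs}
In the remainder of this section, we assume \eqref{eq:hyp}, and $N$ is a large real number.
Constants may depend on $P$ and $\calB$.
Let
\[
S(\alpha):=\sum_{t\in\Z^d\cap N\calB}e(\alpha\cdot P(t)).
\]
For $R\ge1$, put
\begin{align*}
\calD(R)&:=\{(r,\tau)\in(\Q/\Z)^n\times\R^n : \ord r\le R,\ \abs\tau\le R\},\\
\frakM(R)&:=\{r+N^{-2}\tau : (r,\tau)\in\calD(R)\}\subset\T^n.
\end{align*}

\begin{lemma}\label{lem:sup}
If $1\le R\le N^{1/2}$ and $\alpha\notin\frakM(R)$, then $\calN_{N,N}(\alpha)\lesssim N^dR^{-1/n}$.
\end{lemma}

\begin{proof}
We always have $\calN_{N,N}(\alpha)\lesssim N^d$, since $x$ determines $\xi$.
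It thus suffices to show that $\calN_{N,N}(\alpha)\ge N^d/K$, with $1\le K\le N^{1/2}$, implies $\alpha\in\frakM(CK^n)$.

Let $e_j,e_k$ be standard basis vectors, and put $\lambda:=\alpha\cdot B(e_j,e_k)$.
Some line parallel to $e_j$ contains $\gtrsim N/K$ of the points $x$ counted by $\calN_{N,N}(\alpha)$.
Their differences give $\gtrsim N/K$ points of the planar lattice
\[
\Lambda:=\{(q,N^2(\lambda q+\xi)) : q,\xi\in\Z\}
\]
in $[-2N,2N]^2$.
Since $D_2(\Lambda)=N^2$, Lemma~\ref{lem:facts}\eqref{it:count} yields $N/K\lesssim1+N/D_1(\Lambda)$, so $D_1(\Lambda)\lesssim K$.
A non-zero vector of this length has $q\ne0$.
Hence $\lambda$ is within $O(KN^{-2})$ of a fraction with denominator $O(K)$.

Taking $U=W=\Q^d$ in \eqref{eq:hyp} shows that the vectors $B(e_j,e_k)$ span $\Q^n$.
We choose $n$ independent ones and solve for $\alpha$.
It follows that $\alpha$ is within $O(KN^{-2})$ of a rational point of order $O(K^n)$.
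\end{proof}

\begin{proposition}\label{prop:minor}
Let $\eta:=1/(n(8n+2))$. For $1\le R\le N^{1/2}$,
\[
\int_{\T^n\setminus\frakM(R)}\abs{S(\alpha)}\dif\alpha\lesssim N^{d-2n}R^{-\eta}(\log N)^C.
\]
\end{proposition}

\begin{proof}
Let $\theta:=2n/(4n+1)$, so that $\frac12-\theta=n\eta$.
If $k:=\codim B(U,W)\ge1$, then \eqref{eq:hyp} and $k\le n$ give
\[
\theta(\codim U+\codim W)\ge\theta(4k+1)\ge2k.
\]
The outer inequality also holds for $k=0$.
Hence $\gamma(\theta)=2d\theta-2n$.
By \eqref{eq:differencing}, Lemma~\ref{lem:sup}, and Theorem~\ref{thm:lattice}, the integral is
\begin{align*}
&\lesssim(\log N)^{d/2}\bigl(N^{2d}R^{-1/n}\bigr)^{\frac12-\theta}\int_{\T^n}\bigl(N^d\calN_{N,N}(\alpha)\bigr)^\theta\dif\alpha\\
&\lesssim(\log N)^CN^{d-2d\theta}R^{-\eta}N^{2d\theta-2n}.\qedhere
\end{align*}
\end{proof}

\subsection{Major arcs}
The convergence of $\frakS$ and $\frakI$ will be read off from the minor arc estimate, as in \cite{Bir62,RM18}.

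\begin{proof}[Proof of Theorem~\ref{thm:HL}]
Let $R$ be large and $N=R^{2n+4}$.
Distinct points of order at most $2R$ are at least $(2R)^{-2}$ apart, so $(r,\tau)\mapsto r+N^{-2}\tau$ is injective on $\calD(2R)$.
Let $(r,\tau)\in\calD(2R)$ and $q=\ord r$.
Split the sum into residue classes modulo $q$, and compare each part with an integral.
The function $e(N^{-2}\tau\cdot P(t))$ varies by $O(q\abs\tau/N)$ on each cube of side $q$ that meets $N\calB$.
The cubes that meet the boundary contribute $O(qN^{d-1})$ in total.
Therefore
\begin{equation}\label{eq:major}
S(r+N^{-2}\tau)=N^dG(r)I(\tau)+O(R^2N^{d-1}).
\end{equation}
The set $\frakM(2R)$ has measure $O(R^{2n+1}N^{-2n})$.
So the integral of the error term over it is $O(N^{d-2n}R^{-1})$.

Equip $(\Q/\Z)^n\times\R^n$ with the product of counting measure and Lebesgue measure.
Integrating the absolute value of \eqref{eq:major} over $\frakM(2R)\setminus\frakM(R)$, and using Proposition~\ref{prop:minor}, we find
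\[
\int_{\calD(2R)\setminus\calD(R)}\abs{G(r)I(\tau)}\lesssim R^{-\eta}(\log R)^C+R^{-1}\lesssim R^{-\eta/2}.
\]
This inequality does not involve $N$, and it holds for all large $R$.
Summing dyadically, we see that $\abs{G(r)I(\tau)}$ is integrable, and that its integral outside $\calD(R)$ is $O(R^{-\eta/2})$.
Since $G(0)=1$, and $I$ is continuous with $I(0)>0$, both $\frakS$ and $\frakI$ converge absolutely.

The left-hand side of \eqref{eq:HL} equals $\int_{\T^n}S(\alpha)e(-\alpha\cdot\nu)\dif\alpha$.
By Proposition~\ref{prop:minor} and \eqref{eq:major}, this is
\[
N^{d-2n}\int_{\calD(R)}G(r)e(-r\cdot\nu)\,I(\tau)e(-\tau\cdot\nu/N^2)+O(N^{d-2n}R^{-\eta/2}).
\]
Extending the integral to all $(r,\tau)$ proves \eqref{eq:HL} with $\delta=\eta/(4n+8)$.

The positivity statements are proved in the usual way.
By absolute convergence and the Chinese remainder theorem, $\frakS(\nu)$ is the absolutely convergent product over $\ell$ of
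\[
\lim_{k\to\infty}\ell^{k(n-d)}\#\{t\bmod\ell^k : P(t)\equiv\nu\bmod\ell^k\}.
\]
By Hensel's lemma, a non-singular solution in $\Z_\ell^d$ makes this factor positive.
By Fourier inversion, $\frakI$ is a continuous density of the image under $P$ of Lebesgue measure on $\calB$.
Suppose that $P$ is a submersion at an interior point of $\calB$ with image $\mu$.
Then this measure dominates a positive multiple of Lebesgue measure near $\mu$, and so $\frakI(\mu)>0$.
\end{proof}

\appendix
\section{Pencils of large rank and smooth intersections}\label{sec:rank}
This appendix contains the proof of Lemma~\ref{lem:rank}.
Let $U,W\le\Q^d$, and suppose that $Z:=B(U,W)^\perp\le\Q^n$ has dimension $k\ge1$.
By \eqref{eq:rank}, it is enough to find $\lambda\in Z$ with $\rank(\lambda\cdot P)>4k$.
Under condition (1), any non-zero $\lambda\in Z$ will do.

Assume condition (2).
Choose $\lambda\in Z\setminus\{0\}$ such that $\lambda\cdot P$ has the largest possible rank.
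Let $K\le\Q^d$ be the kernel of $B_\lambda$, and let $K'$ be a complement of $K$.
We claim that $\mu\cdot P$ vanishes on $K$ for every $\mu\in Z$.
Otherwise, take $v\in K$ with $\mu\cdot B(v,v)\ne0$.
The Gram determinant of $(\lambda+\epsilon\mu)\cdot B$ on $K'\oplus\Q v$ is
\[
\epsilon\,\mu\cdot B(v,v)\det\bigl(\lambda\cdot B|_{K'}\bigr)+O(\epsilon^2).
\]
It is non-zero for small rational $\epsilon\ne0$, contrary to the choice of $\lambda$.

The restrictions of $P_1,\dotsc,P_n$ to $K$ therefore span a space of dimension at most $n-k$.
If $\dim K>n-k$, they have a common non-zero zero in $K\otimes\mathbb C$.
The gradient of $\lambda\cdot P$ vanishes at that point, which contradicts (2).
Hence
\[
\rank(\lambda\cdot P)=d-\dim K\ge d-n+k\ge3n+1+k>4k.
\]

\end{document}
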